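# Arnold's stochastic web problem and unbounded orbits of the fivefold web map for arbitrarily weak kicks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the harmonic oscillator that receives five sinusoidal kicks per period, together with its averaged Hamiltonian $H$, a sum of five plane waves with pentagonal symmetry. Arnold asked whether the closed level curves of $H$ that surround the origin have bounded diameter. We prove that this holds at every level except $H=1$, where it fails. We also prove that $H$ has no unbounded level curves. In contrast, for an open set of kick strengths accumulating at zero, the kicked oscillator has unbounded orbits and no large invariant circles. Thus there is no positive threshold for unbounded motion in the fivefold stochastic web.

## 1. The main result

Consider the kicked oscillator
$$\ddot x+x=-K\sin x\sum_{n\in\mathbb Z}\delta(t-n\alpha),\qquad \alpha=\frac{2\pi}{5},\quad K>0 .$$
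With $y=\dot x$, the evolution from one kick to the next is the *web map*
$$M_K(x,y)=\big(x\cos\alpha+(y-K\sin x)\sin\alpha,\ -x\sin\alpha+(y-K\sin x)\cos\alpha\big).$$
It was introduced, for $\alpha=2\pi/q$, by Zaslavsky, Zakharov, Sagdeev, Usikov and Chernikov [ZZ]; see also [CS, ZS]. The map $M_K^5$ is close to the time $K$ map of the Hamiltonian
$$H(z)=\sum_{j=0}^{4}\cos(e_j\cdot z),\qquad z=(x,y),\quad e_j=(\cos j\alpha,\sin j\alpha).$$
For $q=3,4,6$ the analogous function is periodic, and its separatrices form an infinite net. The case $q=5$ is the first in which it is only quasi-periodic.

### 1.1. Arnold's problem on level curves

Arnold [A2, Problem 1988-17] asked whether the closed components of $\{H=E\}$ that have the origin in their interior are bounded in diameter.

This is an instance of Novikov's problem with four quasi-periods. Maltsev showed that for potentials with dihedral symmetry open level curves can occur at one level only [Ma2]. At the critical level there are either open curves or arbitrarily large closed ones [Ma1]. Estimates of their size near that level for eightfold symmetry are given in [Ma3]. These results do not decide between the two alternatives, nor do they tell whether large curves surround a given point.

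### 1.2. Conjecture on the absence of a threshold

Numerical experiments in [ZZ, CS, ZS] show orbits that wander along a thin web with the symmetry of a quasicrystal. They led to the following expectation; see [Da].

**Conjecture 1.1.** *The web map has unbounded orbits for every $K>0$.*

For $q=4$ this follows from the work of Jäger, Koropecki and Tal [JKT]. For $q=5$ the saddles of $H$ lie on different levels, while the stochastic layers are exponentially thin in $1/K$. For this reason a small positive threshold has also been asserted; see [SS, §1]. To our knowledge, unbounded orbits for arbitrarily small $K$ have not been established for any $q$ with quasicrystal symmetry.

### 1.3. Statement of the main results

Let $\tau=(1+\sqrt5)/2$. The letters $c,C$ denote positive constants that may change from line to line.

**Theorem 1.2.**

1. *For $E\ne1$, every connected component of $\{H=E\}$ has diameter at most $C/|E-1|$.*
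2. *Every component of $\{H=1\}$ is a smooth closed curve. For every large integer $m$, one of them surrounds the origin and has diameter between $c\tau^{3m}$ and $C\tau^{3m}$.*

**Theorem 1.3.** *There is an open set $\mathcal K\subset(0,\infty)$ with $\inf\mathcal K=0$ such that for every $K\in\mathcal K$:*

1. *$M_K$ has an unbounded forward orbit;*
2. *there is $D=D(K)$ such that no $M_K$-invariant Jordan curve encloses a disc of radius $D$.*

The argument has four steps.

1. (**Barriers**) We find all critical points at level $1$, for all phases of the five waves. We then construct nearly straight curves on which $H\ge1$, and others on which $H\le 1$. The second kind touches the level $1$ only at special points, the *nodes* (Section 2).
2. (**Decagons**) An inequality between two norm forms of $\mathbb Z[\tau]$ gives arbitrarily large decagons in $\{H<1\}$. A parity count gives a level curve between consecutive decagons (Section 3).
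3. (**A heteroclinic crossing**) We follow the separatrix of a node through a long chain of saddles. For arbitrarily small $K$ it crosses the stable manifold of one of them (Section 4).
4. (**Flux**) A large invariant circle would have to cross the barriers near a node, and the lobes of the crossing prevent this. Reversibility then gives an unbounded orbit (Section 5).

### 1.4. Possible extensions of Theorem 1.3

- (**All small $K$**) Theorem 1.3 excludes a threshold, but it does not prove Conjecture 1.1 for every $K$. Section 5 applies to every small $K>0$ at which the separatrix of a node has a crossing. We do not know whether this happens for all small $K$.
- (**Other parameters**) Inequality (7) below has the useful sign only for $K>0$. We do not treat $K<0$ or other values of $q$.

### 1.5. Remarks on the proofs

- The torus of phases is the standard description of a quasicrystal; see [A1]. The special role of the level $1$ was observed numerically in [ZS]. Interpolating Hamiltonians for the fivefold map were studied by Lowenstein [Lo].
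- No exponentially small quantity is estimated. We use instead Ushiki's theorem [U], which is recalled in Appendix B.
- Appendix A builds on the relation between action and flux [MMP], and on Le Calvez's use of gradient lines of generating functions as transversals to the dynamics [LC]. Lemma A.2(1) is a version of a lemma of Mather [Mat] and Oliveira [O].

## 2. The critical level of the averaged Hamiltonian

### 2.1. The torus of phases

Indices are taken modulo $5$, and $J$ is the counterclockwise rotation by $90^\circ$. We have
$$e_{j-1}+e_{j+1}=\tau^{-1}e_j,\qquad e_{j-2}+e_{j+2}=-\tau e_j. \tag{1}$$
Let $\mathbb T=\{\theta\in(\mathbb R/2\pi\mathbb Z)^5:\sum\theta_j=0\}$. For $\omega\in\mathbb T$, the *plane $\omega$* is $\mathbb R^2$, mapped to $\mathbb T$ by $\theta_j(z)=\omega_j+e_j\cdot z$. Each plane is dense, so the preimage of a nonempty open set is relatively dense in $\mathbb R^2$.

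We regard $H=\sum\cos\theta_j$ as a function on every plane. Gradients and critical points always refer to the variable $z$. Section 1 concerns the plane $0$.

Put $s_j=\sin\theta_j$ and $s=(s_0,\dots,s_4)$. The points with $s=0$ are the *half-periods*. A half-period with $H=1$ is a *node*. It has exactly two coordinates equal to $\pi$, and we label it by their indices. The five nodes $\{j,j+1\}$ are called *principal*.

Every tangent vector of $\mathbb T$ has a unique form $(e_j\cdot z+e_{2j}\cdot w)_j$ with $z,w\in\mathbb R^2$. For $n\in\mathbb Z^5$ with $\sum n_j=0$, define $z_n=(X,Y)$ and $w_n=(X',Y')$ by
$$\pi n_j=e_j\cdot z_n+e_{2j}\cdot w_n .$$
Set $p=n_1+n_4$, $q=n_2+n_3$, $p'=n_1-n_4$ and $q'=n_2-n_3$. Then
$$\begin{aligned}X&=-\tfrac{\pi}{\sqrt5}(p/\tau+q\tau),& Y&=\tfrac{2\pi}5\sin36^\circ\,(\tau p'+q'),\\ X'&=-\tfrac{\pi}{\sqrt5}(p\tau+q/\tau),& Y'&=\tfrac{2\pi}5\sin36^\circ\,(p'-\tau q').\end{aligned}\tag{2}$$
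Hence
$$XX'=\frac{\pi^2}{5}(p^2+3pq+q^2),\qquad YY'=\frac{\pi^2}{5\sqrt5}(p'^2-p'q'-q'^2). \tag{3}$$
In particular $|z_n||w_n|\ge c$ for $n\ne0$. By (2) and rotational symmetry, $e_j\cdot z_n=0$ if and only if $e_{2j}\cdot w_n=0$.

The pairs $(z_n,w_n)$ form a lattice in $\mathbb R^4$, and the pairs $(X,X')$ form a lattice in $\mathbb R^2$. In the plane of a half-period $\omega$ we have $\theta(z_n)=\omega+\pi n-(e_{2j}\cdot w_n)_j$. So $\theta(z)$ is close to a half-period exactly when $z$ is close to some $z_n$ with $w_n$ small.

### 2.2. Computation of the critical points

Consider the two-dimensional tori
$$T_j=\{\theta_{j-1}+\theta_{j+1}=\pi,\quad \theta_{j-2}+\theta_{j+2}=\pi\}.$$
On $T_j$ we have $\theta_j=0$ and $H=1$. A plane that meets $T_j$ does so along a straight line orthogonal to $e_j$. Each node lies on two of these tori. For example, $\{2,3\}\in T_1\cap T_4$ and $\{1,4\}\in T_2\cap T_3$.

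**Lemma 2.1.** *Every critical point with $H=1$, in any plane, lies on some $T_j$ and is a nondegenerate saddle. On $T_0$ the critical points are given by $s_1=\tau^2s_2$.*

*Proof.* Choose real representatives with $\sum\theta_j=0$, and write $\theta_1,\theta_4=A\pm a$ and $\theta_2,\theta_3=B\pm b$. The equations $H=1$, $H_x=0$, $H_y=0$ read
$$\begin{gathered}\cos A\cos a+\cos B\cos b=\sin^2(A+B),\\ \tau^{-1}\sin A\cos a-\tau\sin B\cos b=\sin2(A+B),\\ \tau\cos A\sin a+\cos B\sin b=0 .\end{gathered}$$
If $\cos A=\cos B=0$, then $\theta\in T_0$. Suppose $\cos A=0\ne\cos B$. The third and first equations give $\sin b=0$ and $\cos b=\cos B$, so $\sin B=0$. The second then gives $\cos a=0$, and $\theta$ is a node. The case $\cos B=0\neq\cos A$ is the same.

In the remaining case put
$$u=\tan A,\quad v=\tan B,\quad D=(1+u^2)(1+v^2),\quad \lambda=u/\tau+\tau v,$$
and let $P=D\cos A\cos a$ and $Q=D\cos B\cos b$. The equations imply
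$$P+Q=(u+v)^2,\qquad \lambda P=(u+v)\big[2(1-uv)+\tau v(u+v)\big], \tag{4}$$
$$\tau^2\big((1+v^2)D-P^2\big)-(1+u^2)D+Q^2=0. \tag{5}$$
If $\lambda=0$, the second equation of (4) becomes $v(2+\tau^2v^2)=0$, so $u=v=0$. Then $P=-Q$, and (5) gives $P^2=1$. Again $\theta$ is a node.

If $\lambda\ne0$, then (4) gives
$$\begin{aligned}\lambda(P-1-v^2)&=\tau^{-2}\big[(\tau^2+1)u+v+uv(\tau v-u)\big],\\ \lambda(Q-1-u^2)&=-\big[\tau^2u+(\tau^2+1)v-\tau uv(u+\tau v)\big].\end{aligned}$$
Substituting and using $\tau^2=\tau+1$, we find that the left side of (5) equals
$$\tau(1+\lambda^2)(P-1-v^2)(Q-1-u^2).$$
Hence $\cos a=\cos A$ or $\cos b=\cos B$, so some $\theta_j$ vanishes modulo $2\pi$. Rotate the indices so that $\theta_0=0$, and repeat the argument. If we arrive at the last case again, then $u+v=0$. So $P=Q=0$ by (4), which contradicts (5). This proves that $\theta\in\bigcup T_j$.

On $T_0$ we have $s=(0,s_1,s_2,s_2,s_1)$ and
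$$H_y=H_{yy}=0,\qquad H_x=\tau s_2-s_1/\tau,\qquad H_{xy}=\sin2\alpha\,(\tau\cos\theta_2-\cos\theta_1).$$
At a critical point $|s_2|\le\tau^{-2}$. Therefore $\tau|\cos\theta_2|>1$ and $H_{xy}\neq0$. ∎

By compactness there is $\eta_0>0$ such that the critical points with $|H-1|\le2\eta_0$ are uniformly nondegenerate and uniformly separated saddles. A *Morse disc* of a saddle is a neighborhood that is a disc in Morse coordinates. If the saddle value is less than $1$, then $\{H<1\}$ meets this disc in a connected set.

**Lemma 2.2.** *Let $\omega\in T_j\cap T_{j'}$ be a node, $j\ne j'$. For small $w$, the saddle near the origin of the plane $\omega+(e_{2i}\cdot w)_i$ has the value*
$$1+(e_{2j}\cdot w)(e_{2j'}\cdot w)\,h(w),$$
*where $h$ is analytic and $h(0)\ne0$. If the node is principal, then $h(0)<0$.*

*Proof.* If $e_{2j}\cdot w=0$, the plane contains a line of $T_j$ through the origin. The normal derivative of $H$ has a simple zero on this line near the origin, so the saddle value is $1$. The same holds for $j'$. This gives the factorization.

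To find $h(0)$, take the node $\{2,3\}$ or $\{1,4\}$, and a horizontal $w$. The product of the two linear factors is then positive. By symmetry the saddle lies in the subspace $\theta-\omega=(-2a-2b,a,b,b,a)$. There the quadratic part of $H$ is $-(a+b)(3a+b)$ for $\{2,3\}$, and $-(a+b)(a+3b)$ for $\{1,4\}$.

Both forms are nondegenerate and indefinite. In the direction $(a,b)=(\cos\alpha,\cos2\alpha)$ of the plane, the first is positive and the second is negative. The critical value along a parallel line has the opposite sign. ∎

### 2.3. Ridges and valleys

Let $(v_0,\dots,v_5)=(\tfrac12s_0e_0,\,s_1e_1,\dots,s_4e_4,\,\tfrac12s_0e_0)$, and put
$$H_1=\frac12\sum_{a<b}\det(v_a,v_b). \tag{6}$$
At a critical point $\sum s_je_j=0$. There $H_1$ is the signed area of a closed polygon, so it is invariant under rotation of the indices. At a critical point on $T_0$,
$$H_1=\frac{\sin36^\circ}{2}\big(-s_1^2+2\tau^2s_1s_2+\tau s_2^2\big)=\frac{\sin 36^\circ}{2}(\tau^4+\tau)s_2^2 .$$
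Consequently
$$H_1\ge c|s|^2\quad\text{at all critical points with }H=1. \tag{7}$$

A family of smooth functions $\Phi$ on $\mathbb T$, depending smoothly on $K$, is called *admissible* if
$$\Phi=H+KH_1+O(K^2|s|^2).$$

Let $\ell$ be a line orthogonal to $e_j$ in some plane. The pair $(\theta_{j-1}+\theta_{j+1},\ \theta_{j-2}+\theta_{j+2})$ is constant on $\ell$. We call $\ell$ an *$\varepsilon$-ridge* if this pair is within $\varepsilon$ of $(\pi,\pi)$, and an *$\varepsilon$-valley* if it is within $\varepsilon$ of $(\pi,0)$.

In the plane $0$, the line $x=\tau\pi(2m+1)$ has the pair $(\pi,-\tau^2\pi(2m+1))$. Since $\tau^2$ is of bounded type, ridges and valleys of each of the five directions occur with gaps at most $C/\varepsilon$.

Put
$$\ell^\pm=\{z\pm\tfrac1{20}\nabla H(z):z\in\ell\},$$
and let $\Delta(z)$ be the distance from $\theta(z)$ to the set of principal nodes.

**Lemma 2.3.** *Let $\Phi$ be admissible and let $K\ge0$ be small.*

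1. *If $\ell$ is an $\varepsilon$-ridge, then $\Phi\ge1+cK|s|^2-C\varepsilon$ on $\ell^+$.*
2. *If $\ell$ is an $\varepsilon$-valley, then $\Phi\le1-c\Delta^2+C\varepsilon$ on $\ell^-$.*

*Proof.* By Lipschitz continuity on $\mathbb T$ we may take $\varepsilon=0$. Since $\|D^2H\|\le5/2$, the displacement $\pm\nabla H/20$ raises or lowers $H$ by at least $|\nabla H|^2/40$.

On a ridge, $H=1$, and (7) gives $H_1\ge c|s|^2-C|s||\nabla H|$. So on $\ell^+$
$$\Phi-1\ge\tfrac1{40}|\nabla H|^2+K\big(c|s|^2-C|s||\nabla H|\big)-CK^2|s|^2\ge \tfrac c2K|s|^2 .$$

On a vertical valley, $H=2\cos\theta_2-1$ and $H_x=-s_1/\tau$. So on $\ell^-$
$$H\le1-2(1-\cos\theta_2)-cs_1^2\le1-c\Delta^2,$$
because the two subtracted terms vanish together only at the nodes $\{0,1\}$ and $\{4,0\}$. Finally $|\Phi-H|\le CK\Delta^2$.

In these estimates the right sides are evaluated on $\ell$. The displacement increases $|s|$ and $\Delta$ by at most a bounded factor. ∎

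### 2.4. Construction of walls

Let $f_k$ be the Fibonacci numbers, with $f_1=f_2=1$. Then
$$f_{k-2}^2-3f_{k-2}f_k+f_k^2=(-1)^k,$$
and $f_k$ is even exactly when $3\mid k$. We use two configurations, with $k$ large:

- **(A)** the plane $\omega=0$, with $(p,q)=(f_{k-2},-f_k)$ and $3\mid k$;
- **(B)** the plane $\omega=(\pi,0,0,0,\pi)$, with $(p,q)=2(f_{k-2},-f_k)$ and $3\nmid k$.

Let $X,X'$ be given by (2). Thus $X=\pi\tau^{k-1}/\sqrt5$ in case (A), and twice this in case (B). In both cases $X'=O(1/X)$, and the line $x=X$ is an $O(1/X)$-valley.

Let $L$ be the segment $|y|\le X\tan18^\circ$ of this line. Its ends are the points $z_n$ with
$$n=(-p-q,\,p,\,-p,\,p+q,\,0)\quad\text{(upper)},\qquad n=(-p-q,\,0,\,p+q,\,-p,\,p)\quad\text{(lower)}.$$
They satisfy $e_4\cdot z_n=0$ and $e_1\cdot z_n=0$ respectively, and $w_n=O(1/X)$. In case (A), $H=-3+o(1)$ at both ends. In case (B), both ends correspond to the node $\omega=\{4,0\}$ itself.

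**Lemma 2.4.** *Fix a small size for the Morse discs, and let $k$ be large.*

*In case (A), the curve $L^-$ can be modified inside Morse discs so that it lies in $\{H<1\}$.*

*In case (B), the same holds for the part of $L^-$ between the Morse discs at the two ends. The saddle at the upper end has value less than $1$.*

*Proof.* By Lemma 2.3, $H<1$ on $L^-$ except near points $z_n$ for which $w_n$ is small and $\omega+\pi n$ is one of the nodes $\{0,1\}$, $\{4,0\}$. By discreteness of the two lattices, such an $n$ has the given $p,q$, and $z_n\in L$. It suffices to show that the corresponding saddles have value less than $1$, except at the lower end in case (B).

In case (A), $p'$ is odd, so $|p'^2-p'q'-q'^2|\ge1$. In case (B), $p'$ is even. Also $n_2,n_3$ are even, so $q'\equiv q\equiv2\pmod 4$. Hence $|p'^2-p'q'-q'^2|\ge4$. In both cases (3) gives $|YY'|\ge|XX'|/\sqrt5$. Therefore
$$|Y'|\ge\frac{\cot18^\circ}{\sqrt5}\,|X'|=\cot36^\circ\,|X'| .$$

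This inequality implies
$$(e_1\cdot w_n)(e_2\cdot w_n)\ge0,\qquad (e_3\cdot w_n)(e_4\cdot w_n)\ge0 .$$
These are the products in Lemma 2.2 for the nodes $\{4,0\}\in T_1\cap T_3$ and $\{0,1\}\in T_2\cap T_4$.

The first product vanishes only if $e_2\cdot w_n=0$, that is, at the lower end. The second vanishes only if $e_3\cdot w_n=0$, that is, at the upper end, which does not correspond to the node $\{0,1\}$. Lemma 2.2 finishes the proof. ∎

## 3. Construction of large closed level curves

In this section we prove Theorem 1.2. We work in the plane $0$, and $\theta_j=e_j\cdot z$ are real numbers.

### 3.1. Boundedness

On an $\varepsilon$-ridge we have $|H-1|\le C\varepsilon$. Take $\varepsilon=c|E-1|$. The ridges of two directions then form a grid that avoids $\{H=E\}$ and whose cells have diameter at most $C/|E-1|$. This proves part 1.

The plane $0$ does not meet $T_j$, since $\tau^2$ is irrational. By Lemma 2.1, the value $1$ is regular.

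Apply Lemma 2.4 in case (A) with $k=3m$, and extend the path to the ends of $L$, where $H$ is close to $-3$. The function $H$ is invariant under rotation by $36^\circ$. The ten rotated copies of the path form a closed curve $\mathcal C_m\subset\{H<1\}$. It stays at bounded distance from a regular decagon of inradius $\pi\tau^{3m-1}/\sqrt5$ and passes through its vertices.

These curves wind around larger and larger discs. Hence every component of $\{H=1\}$ is a smooth closed curve.

### 3.2. Two types of level curves

Put
$$\mu_j=\cos\frac{\theta_{j-1}+\theta_{j+1}}2,\qquad \sigma_j=\sin\frac{\theta_j}2,\qquad \Pi=\mu_0\mu_1\mu_2\mu_3\mu_4 .$$
Elementary trigonometry and $\sum\theta_j=0$ give
$$\tfrac14(H-1)=\mu_2\sigma_1\sigma_3+\mu_3\sigma_2\sigma_4+\mu_2\mu_3\cos(\theta_0/2). \tag{8}$$

**Lemma 3.1.** *On each component of $\{H=1\}$, the function $\Pi$ has isolated zeros and does not change sign.*

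*Proof.* Suppose $H=1$ and $\mu_2=0$. Then $\mu_3=\pm\sigma_0$, and (8) gives $\sigma_0\sigma_2\sigma_4=0$. The case $\sigma_2=0$ is impossible, since $\theta_1+\theta_3=\theta_2/\tau$ is an odd multiple of $\pi$. If $\sigma_0=0$, then $\mu_3=0$. If $\sigma_4=0$, then $\mu_1=0$. So, after a rotation of the indices, every zero of $\Pi$ on the level set satisfies
$$\sigma_0=\mu_2=\mu_3=0 .$$

At such a point no other $\sigma_i$ vanishes. Indeed, if $\sigma_1\sigma_3=0$, then $\theta_0+\theta_1$ and $\theta_3$ are multiples of $\pi$ of opposite parity. This contradicts $\theta_0+\theta_1=-\tau\theta_3$. The case $\sigma_2\sigma_4=0$ is symmetric. By the first paragraph it follows that $\mu_0\mu_1\mu_4\ne0$.

Near the point, (8) gives on the level set
$$\mu_2\mu_3=-\mu_3^2\,\frac{\sigma_2\sigma_4}{\sigma_1\sigma_3+\mu_3\cos(\theta_0/2)}. \tag{9}$$
It also shows that $\mu_3=0$ implies $\mu_2=0$. So the zero is isolated and the sign does not change. ∎

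We call a level curve *positive* or *negative* according to the sign of $\Pi$ on it.

### 3.3. A parity count

Parametrize the vertical axis by $y=\pi t/\sin36^\circ$. On it $\theta_0=0$, $\theta_4=-\theta_1$ and $\theta_3=-\theta_2$, so
$$H-1=4\cos\frac{\pi\tau^2t}{2}\,\cos\frac{\pi t}{2\tau},\qquad \Pi=\cos^2\frac{\pi t}2\,\cos^2\frac{\pi t}{2\tau}.$$
All zeros of $H-1$ on the axis are simple.

- If $\tau^2t$ is an odd integer, then $\Pi>0$. The level curve through this point is positive.
- If $t/\tau$ is an odd integer, then $\mu_2=\mu_3=0$, while $\mu_0\mu_1\mu_4>0$ and $\sigma_1\sigma_2\sigma_3\sigma_4>0$. By (9), the level curve through this point is negative.

The curve $\mathcal C_m$ has a vertex on the axis at $t_m=\tau^{3m-2}/\sqrt5$. We have $t_m/\tau=f_{3m-3}+o(1)$, and $f_{3m-3}$ is even. So the negative curves cross the segment $[t_m,t_{m+1}]$ exactly
$$\tfrac12(f_{3m}-f_{3m-3})=f_{3m-2}$$
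times. This number is odd, so some negative curve crosses the segment an odd number of times.

That curve separates $\mathcal C_m$ from $\mathcal C_{m+1}$. Its interior contains one of them, and hence the origin. It is itself enclosed by $\mathcal C_{m+2}$. This proves Theorem 1.2. ∎

## 4. Existence of a heteroclinic crossing

### 4.1. The map and its symmetries

In every plane define the shears
$$S_j^t(z)=z-tK\sin\theta_j(z)\,Je_j,\qquad S_j=S_j^1,$$
and put
$$F=S_0^{1/2}S_4S_3S_2S_1S_0^{1/2}.$$
In the plane $0$ we have $F=G^5$, where $G=S_0^{1/2}M_KS_0^{-1/2}$. It is therefore enough to prove Theorem 1.3 for $F$.

All these maps act on $\mathbb T$ and send planes to planes. We use three symmetries.

- $G$ commutes with $F$ and permutes the principal nodes cyclically.
- $\theta\mapsto-\theta$ commutes with $F$ and fixes each node.
- The reflection $R(x,y)=(x,-y)$, which acts by $\theta_j\mapsto\theta_{-j}$, satisfies $RFR=F^{-1}$ and permutes the principal nodes.

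From now on $0<K<K_0$, where $K_0$ is a small constant. Each node is a hyperbolic fixed point of $F$ in its own plane.

A *branch* of a hyperbolic fixed point is a component of its stable or unstable manifold with the point removed. Branches are analytic curves, and they are invariant because $F$ is $C^1$-close to the identity. Two branches *cross* if at some isolated intersection point one passes from one side of the other to the opposite side. By Theorem B.1, a stable and an unstable branch never share an arc. In particular, crossings persist under small changes of $K$ and of the plane.

Let $\mathcal K$ be the set of $K\in(0,K_0)$ for which each branch of each principal node crosses a branch of some hyperbolic fixed point. This set is open.

**Proposition 4.1.** $\inf\mathcal K=0$.

By the symmetries, it suffices to find a crossing for one branch of one principal node. In the rest of this section we work in the plane $\omega=(\pi,0,0,0,\pi)$ and denote its origin by $N$.

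The two ridges through $N$ have the directions $-18^\circ,162^\circ$ and $126^\circ,306^\circ$. By the proof of Lemma 2.2, $H>1$ near $N$ between $-54^\circ$ and $-18^\circ$. So for the vector field $J\nabla H$ the directions $-18^\circ,162^\circ$ are outgoing, and $126^\circ,306^\circ$ are incoming. We follow the unstable branch with direction close to $-18^\circ$.

### 4.2. Motion of the saddle values

The shear $S_j$ is the time $K$ map of $J\nabla\cos\theta_j$. The Baker–Campbell–Hausdorff formula gives a function
$$\Psi=H+KH_1+\dots+K^{29}H_{29}$$
on $\mathbb T$ such that $F$ differs from the time $K$ map of $J\nabla\Psi$ by $O(K^{30})$. Its first correction is the function (6).

Each $H_i$ with $i\ge1$ is a combination of iterated Poisson brackets of the functions $\cos\theta_j$. It is therefore even and vanishes at the half-periods, so $H_i=O(|s|^2)$. Thus $\Psi$ is admissible, and
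$$\Psi\circ F-\Psi=O(K^{30}),\qquad F=\mathrm{id}+KJ\nabla\Psi+O(K^2|\nabla\Psi|)+O(K^{30}). \tag{10}$$

Let $P\ne N$ be a critical point of $H$ with $|H(P)-1|\le\eta_0$. It continues to a critical point $P(K)$ of $\Psi$. Put
$$a_P(K)=\Psi(P(K))-1 .$$
By (3) we have $|s(P)|\ge c/|P|$.

**Lemma 4.2.** *The function $a_P$ has at most one zero $K_P$ in $(0,2K_0]$, and it changes sign there. Put $K_P=\infty$ if there is no zero. Then*
$$|a_P(K)|\ge c\,|s(P)|^2\min\big(K,\,|K-K_P|\big)\qquad\text{for }0<K<K_0 .$$

*Proof.* Since $P(K)-P=O(K|s|)$, we have $a_P'(K)=H_1(P)+O(K|s|^2)$. It therefore suffices to show that every $P$ satisfies
$$|H(P)-1|\ge c|s|^2\qquad\text{or}\qquad H_1(P)\ge c|s|^2 .$$

Otherwise there is a sequence of critical points with $H-1=o(|s|^2)$ and $H_1\le o(|s|^2)$. By (7), its limit points in $\mathbb T$ are nodes. Near a node, the parameter $w$ of Lemma 2.2 has size comparable to $|s|$. By that lemma, along a subsequence the direction of $w$ tends to one of the two lines on which the saddle value is $1$. On these lines $H_1\ge c|s|^2$ by (7), which is a contradiction. ∎

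### 4.3. Itineraries

Fix a small $r>0$, and then $\eta\ll r^2$ with $2\eta<\eta_0$. A *vertex* is a critical point $P$ with $|H(P)-1|\le2\eta$. Let $D_P$ be the disc of radius $r$ around it.

Outside these discs, $|\nabla H|\ge c$ on the band $\{|H-1|\le\eta\}$. This part of the band is thus a disjoint union of strips of width at least $c$, foliated by level curves and oriented by $J\nabla H$. We call them *edges*. Each vertex has two incoming and two outgoing edges.

For small $K$, each edge contains exactly one arc of $\{\Psi=1\}$, which runs along it. Inside $D_P$, this level set joins a given incoming edge to one or the other outgoing edge, according to the sign of $a_P(K)$.

Let $P^0$ be the first saddle after $N$ on the ridge in the direction $126^\circ$. We take $r$ and $\eta$ so small that the segment $[P^0,N]$ stays away from all discs other than $D_{P^0}$ and $D_N$.

The *limiting itinerary* $P_1,P_2,\dots$ is the following sequence of vertices. Leave $N$ in the direction $-18^\circ$. At each vertex $P$, turn according to the sign that $a_P(K)$ has for $K>0$ close to $0$.

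**Lemma 4.3.** *For arbitrarily large $X$, the limiting itinerary has an initial part $P_1,\dots,P_\nu$ such that:*

1. *it does not contain $N$, and it lies with its edges in $\{|z|\le2X\}$;*
2. *the number $\nu$ and the total length of its edges are at most $CX^2$;*
3. *$K_{P_\nu}\le C_1/X$, where $C_1$ does not depend on $X$.*

*Proof.* Take configuration (B), and consider the triangle with vertex $N$ and opposite side $L$. Its lower side lies on a $0$-ridge and its upper side on a $0$-valley. Let $Q$ be the saddle at distance $O(1/X)$ from the lower end of $L$.

Deform the boundary of the triangle as follows. Displace the lower side by $+\nabla H/20$ and the upper side by $-\nabla H/20$. Replace $L$ by the path of Lemma 2.4, using Morse discs much smaller than $r$. At the upper corner, join the two pieces inside $\{H<1\}$. Close the curve by a short segment near $Q$, well inside $D_Q$.

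Let $K>0$ be very small, depending on $X$. By Lemmas 2.3 and 2.4, the resulting closed curve meets $\{\Psi=1\}$ only at $N$ and on the short segment.

Since $|\nabla H(z)|\le\frac52\min(|z-N|,|z-Q|)$, the displacement changes directions seen from $N$ or $Q$ by less than $8^\circ$. Near $N$, the lower side is displaced out of the triangle. Hence the closed curve has winding number $\pm1$ about the initial part of the separatrix $\gamma$ of $\Psi$ that leaves $N$ near the direction $-18^\circ$. It has winding number $0$ about the two incoming separatrices near $N$, and about the entrance of $D_Q$ in the direction $306^\circ$.

In $\{|z|\le 2X\}$ the level set $\{\Psi=1\}$ has no critical point other than $N$. So $\gamma$ must reach the closed curve. Therefore it enters $D_Q$, and it does so through the edge in the direction $126^\circ$.

Up to this moment $\gamma$ follows the limiting itinerary and uses no edge twice. Let $P_\nu$ be the vertex preceding $Q$. Properties 1 and 2 follow.

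Near $Q$ the phases are a small perturbation of those near $N$, with the parameter $-w_n$ of the lower end. So $P_\nu$ is close to $Q+P^0$, and
$$H(P_\nu)-1=\sum_j s_j(P^0)\,e_{2j}\cdot w_n+O(X^{-2}).$$
The point $P^0$ lies on $T_3$ and is not a node. By Lemma 2.1 it has $s_3=0$, $s_0=s_1\neq0$ and $s_2=s_4=\tau^2s_0$. By (1), the sum equals $s_0(\tau^{-1}-\tau^3)\,e_1\cdot w_n$.

Since $e_2\cdot w_n=0$, we have
$$e_1\cdot w_n=\tau X'=(-1)^k\,\frac{4\pi^2\tau}{5X}.$$
Choose the parity of $k$ so that $a_{P_\nu}(0)<0$. Then $|a_{P_\nu}(0)|\le C/X$, while $a'_{P_\nu}\ge c$ by (7). This gives property 3. ∎

### 4.4. Proof of Proposition 4.1

**Choice of a parameter interval.** Put $\kappa_0=2C_1/X$ and $\kappa_j=\min(\kappa_{j-1},K_{P_j})$. This sequence drops by at least $C_1/X$ in at most $CX^2$ steps. So for some $i$ we have $\kappa_{i-1}-\kappa_i\ge cX^{-3}$. Let
$$K_*=\kappa_i=K_{P_i},\qquad I=[K_*-K_*^4,\ K_*+K_*^4].$$
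For $K\in I$ we have $1/X\ge cK$, and hence $|s(P_j)|\ge cK$ for $j\le i$. If $X$ is large, Lemma 4.2 gives the following.

- For $j<i$ and all $K\in I$, the number $a_{P_j}(K)$ has its limiting sign and $|a_{P_j}(K)|\ge K^7$.
- At the two ends of $I$, the numbers $a_{P_i}(K)$ have opposite signs and $|a_{P_i}(K)|\ge K^7$.

**Orbits follow the itinerary.** Consider an orbit of $F$ for as long as $|\Psi-1|\le K^{10}$ on it. Inside an edge it advances by at least $cK$ per step.

Suppose it enters a disc $D_P$ with $|a_P(K)|\ge K^7$. Choose Morse coordinates in which $\Psi-\Psi(P(K))=uv$, with $u$ the expanding coordinate. The product $uv$ keeps the sign of $-a_P(K)$, and $|uv|\ge K^7/2$.

By (10), each step has size $O(K)$ relative to $|(u,v)|$, so the orbit stays in one quadrant. Each step also increases $u^2-v^2$ by at least $cK(u^2+v^2)\ge cK^8$. Thus the orbit leaves $D_P$ within $K^{-9}$ steps, through the same edge as the curve $\{\Psi=1\}$.

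Let $\mathcal J_K\subset D_N$ be a compact fundamental arc of the unstable branch of $F$, near the exit from $D_N$ and depending continuously on $K\in I$. After $K^{-2}$ backward steps its points are exponentially close to $N$. By (10), $|\Psi-1|\le CK^{28}$ on $\mathcal J_K$.

By Lemma 4.3, passing the edges and the discs up to $D_{P_i}$ takes at most $K^{-12}$ steps. During this time $\Psi$ changes by $O(K^{18})$, so the assumption $|\Psi-1|\le K^{10}$ remains valid. Hence, for every $K\in I$, every orbit from $\mathcal J_K$ follows the itinerary and enters $D_{P_i}$.

**The crossing.** The map $F$ has a hyperbolic fixed point near $P_i$. Its local stable manifold divides a neighborhood of $D_{P_i}$ into two sides, which $F$ locally preserves. Each orbit from $\mathcal J_K$ arrives on this manifold or on one of its sides.

Let $I_1,I_2\subset I$ be the sets of parameters for which some orbit arrives on the first, respectively the second side. They are open in $I$, and they cover $I$ by Theorem B.1. Both are nonempty, because at the two ends of $I$ the orbits leave $D_{P_i}$ through opposite edges.

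So there is $K\in I_1\cap I_2$. For this $K$, analyticity and Theorem B.1 show that only finitely many points of $\mathcal J_K$ arrive on the stable manifold. At one of them the side changes, and this is a crossing. Since $K\le3C_1/X$, the proposition follows. ∎

## 5. Derivation of instability

Fix $K\in\mathcal K$. We return to the plane $0$ and use the notation of Appendix A. Thus $\delta=F-\mathrm{id}$, $F_t=\mathrm{id}+t\delta$ and $\xi=-J\delta$.

### 5.1. The action function

Let $z_0=z,z_1,\dots,z_6=F(z)$ be the successive images of $z$ under the six shears that form $F$. Let $\mathcal A(z)$ be the signed area of the polygon with these vertices. Put $t_0=t_5=\frac12$ and $t_1=\dots=t_4=1$, and define
$$\Phi(z)=\sum_{i=0}^{5}t_i\cos\theta_i(z_i)-\mathcal A(z)/K .$$

The sum equals $H+2KH_1+O(K^2|s|^2)$, and $\mathcal A=K^2H_1+O(K^3|s|^2)$. Hence $\Phi$ is admissible.

Let $m_i$ be the midpoint of $[z_i,z_{i+1}]$, and let $m=z+\delta/2$. Then
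$$d\mathcal A=\sum_i\det(dm_i,z_{i+1}-z_i)-\det(dm,\delta),$$
and the $i$-th term of the sum equals $Kt_i\,d\cos\theta_i(z_i)$. Therefore
$$K\,d\Phi=\det(dm,\delta).$$
By (11) below, $\Phi$ is the flux function of the whole plane.

The trajectories of $\xi$ are bounded. Indeed, $\xi=K(\nabla H+O(K))$ in the $C^1$ norm. So in $\{|H-1|\le\eta_0\}$ the zeros of $\xi$ are uniformly separated, and $|\xi|$ is bounded below away from them. This set contains a uniform neighborhood of a grid of ridges with bounded cells. Each passage of a trajectory through this neighborhood increases $\Phi$ by a fixed amount. Since $\Phi$ is bounded and monotone along trajectories, there are only finitely many passages.

Thus Appendix A applies. Let $V$ be a *test disc* as defined there, with complement $Z$ and constant $E$.

### 5.2. Colors near a node

A fixed point $N$ of $F$ with $\Delta(N)$ small is hyperbolic, and it is a saddle of $\Phi$. Let $B_N$ be an open Morse disc for $\Phi$ at $N$, of fixed small size.

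**Lemma 5.1.** *There are $\rho,\sigma>0$, independent of $V$, with the following property. If $\Delta(N)\le\rho$ and $|\Phi(N)-E|<\sigma$, then all four branches of $N$ lie in the same set $U\in\{V,Z\}$. Moreover, all points of $B_N\cap\{\Phi\ne E\}$ have color $U$.*

*Proof.* We first work in the plane of a principal node $N$. The local branches divide $B_N$ into four quadrants. Since $K$ is small, each quadrant contains one local separatrix of $\xi$ at $N$. Let $\beta\subset B_N$ be a short piece of it, from $N$ to a point $q$. The set
$$W_\beta=\bigcup_{0\le t\le1}F_t(\beta)$$
is the wedge between $\beta$ and $F(\beta)$. Every orbit that traverses the quadrant close enough to $N$ has a point in $W_\beta$.

Let $b$ be one of the two branches that bound the quadrant. Since $K\in\mathcal K$, it has a crossing. By Lemma A.2, the lobes of this crossing contain a one-sided neighborhood of some point of $b$, on the side of our quadrant. Orbits from this neighborhood traverse the quadrant arbitrarily close to $N$. So the interior of $W_\beta$ contains a closed ball that some iterate of $F$ maps into the lobes.

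There are finitely many choices of the node, the quadrant and the branch. Let $2\sigma K$ be the smallest area of the corresponding balls. All these objects persist in nearby planes, and hence at every fixed point of the plane $0$ with $\Delta(N)\le\rho$, if $\rho$ is small.

Now suppose that $b\subset U$, where $U\in\{V,Z\}$. By Lemma A.2 the lobes lie in $U$, and so does the ball. Suppose $\Phi$ increases along $\beta$ from $N$ to $q$; the other case is symmetric. By (11),
$$\Phi(q)-\Phi(N)\ \ge\ \Phi_U(q)-\Phi_U(N)\ \ge\ 2\sigma .$$
Since $N$ is fixed, $\Phi_U(N)$ equals $0$ or $\Phi(N)-E$. Hence $\Phi_U(q)>0$ and $\Phi(q)>E$. So $q$ has color $U$.

It follows that two adjacent branches lie in the same set, and therefore all four do. The four points $q$ have the color of this set. Finally, each component of $B_N\cap\{\Phi\neq E\}$ contains one of these points. ∎

### 5.3. Propagation along the barriers

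For $\rho_1>0$, let $\mathcal N$ be the set of fixed points of $F$ with $\Delta<\rho_1$. It is relatively dense in $\mathbb R^2$ and invariant under $R$.

**Proposition 5.2.** *If $\rho_1$ is small enough, then every test disc that contains one point of $\mathcal N$ contains all branches of all points of $\mathcal N$.*

*Proof.* Call $B_N$ *good* if $\Delta(N)\le\rho$ and $|\Phi(N)-1|<\sigma/2$. Choose $\rho'>0$ so that every point with $\Delta\le\rho'$ lies in a good disc.

Let $\Gamma^+$ be the union of the curves $\ell^+$ over all $\varepsilon$-ridges, and $\Gamma^-$ the union of the curves $\ell^-$ over all $\varepsilon$-valleys. Both sets are connected, since curves of different directions intersect. By Lemma 2.3 we can choose $\sigma_1<\sigma/2$, and then $\varepsilon$, so that
$$\Phi>1-\sigma_1\ \text{ on }\Gamma^+,\qquad \Phi<1+\sigma_1\ \text{ on }\Gamma^-,\qquad \Phi<1-\sigma_1\ \text{ on }\Gamma^-\cap\{\Delta\ge\rho'\}.$$

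Every principal node lies on a ridge and on a valley. So for small $\rho_1$, each $N\in\mathcal N$ has a good disc. Inside this disc, $N$ is joined to $\Gamma^+$ and to $\Gamma^-$ by segments on which $|\Phi-1|<\sigma_1$. None of these choices depends on $V$.

If $E\le1-\sigma_1$, then $\Gamma^+\cup\mathcal N$ lies in one component of $\{\Phi>E\}$. If $E\ge1+\sigma_1$, then $\Gamma^-\cup\mathcal N$ lies in one component of $\{\Phi<E\}$. In both cases Lemma A.1 gives $\mathcal N\subset V$. Since $V$ is open and invariant, it contains the branches as well.

If $|E-1|<\sigma_1$, then Lemma 5.1 applies to all good discs. So the color extends to a locally constant function on the union of $\{\Phi\ne E\}$ and the good discs. This union contains $\Gamma^-$. Hence the discs $B_N$ with $N\in\mathcal N$ all have one color, and all their branches lie in the set of that color. Some of these branches lie in $V$, so all of them do. ∎

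### 5.4. Proof of Theorem 1.3

**Part 2.** Suppose an invariant Jordan curve encloses a sufficiently large disc. Its interior $V$ then contains a point of $\mathcal N$, and $V$ is a test disc. By Proposition 5.2, $\mathcal N\subset\overline V$. This is impossible, since $\mathcal N$ is unbounded.

**Part 1.** Suppose that all forward orbits are bounded.

*Step 1: the closure of each branch $b$ of each $N\in\mathcal N$ contains $\mathcal N$.* Otherwise some $N'\in\mathcal N$ lies in a component $V$ of $S^2\setminus\overline b$. This component is an invariant open disc that contains $N'$ and not $N$. So it is a test disc, and Proposition 5.2 gives $b\subset V$, a contradiction.

*Step 2: the branch $b$ crosses the branch $Rb$ of $RN$.* By Step 1, the analytic curve $b$ passes at some point from one side of the horizontal axis to the other.

If its tangent there is not vertical, then $b$ and $Rb$ are locally the graphs $y=\pm g(x)$, and they cross. Otherwise they are the graphs $x=g(\pm y)$. The odd function $g(y)-g(-y)$ is not identically zero by Theorem B.1, so they cross again.

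*Step 3: if $N,N'\in\mathcal N$ and $N\notin\{N',RN'\}$, then each unstable branch $b$ of $N$ crosses a stable branch of $RN'$.* By the Hartman–Grobman theorem, $F$ near $N'$ is conjugate to $(u,v)\mapsto(2u,v/2)$ on a square $|u|,|v|\le1$ that does not contain $N$. By Step 1, $b$ contains arcs in the square that join points arbitrarily close to its center to its boundary. We may assume that they all end on the same side.

Suppose this side is $u=\pm1$. Iterating suitable subarcs forward, we obtain arcs of $b$ that run along the segment $\frac18\le\pm u\le1$, $v=0$, from end to end and arbitrarily close to it. This segment lies on an unstable branch $b'$ of $N'$. By Step 2, it has a crossing with $Rb'$ in its interior. A short arc of $Rb'$ then separates the two ends of a thin neighborhood of the segment. Hence $b$ meets $Rb'$ and, by analyticity, crosses it.

If the side is $v=\pm1$, the same argument with backward iterates shows that $b$ meets an unstable branch of $RN'$. This is impossible, since $RN'\ne N$.

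*Step 4: construction of an unbounded orbit.* Choose $N_k\in\mathcal N$ with $|N_k|$ strictly increasing to infinity. By Step 3, both unstable branches of $N_k$ cross $W^s(N_{k+1})$.

Let $\mathcal J$ be a nondegenerate compact arc of $W^u(N_0)$ that meets $W^s(N_k)$. By Theorem B.1, it has no subarc in $W^s(N_k)$. As in Step 3, its forward iterates run along an unstable branch of $N_k$. So $\mathcal J$ meets $W^s(N_{k+1})$.

By induction we obtain nested compact arcs $\mathcal J_k$ and times $n_k\ge 0$ such that $\mathcal J_k$ meets $W^s(N_k)$ and $F^{n_k}(\mathcal J_k)$ lies within distance $1$ of $N_k$. A point of $\bigcap\mathcal J_k$ has an unbounded forward orbit. This contradicts our assumption.

Together with Proposition 4.1, this proves Theorem 1.3. ∎

## Appendix A. Flux of invariant sets

Let $F=\mathrm{id}+\delta$ be a smooth area-preserving diffeomorphism of $\mathbb R^2$ with $\|D\delta\|\le\frac12$, and let $K>0$ be a normalizing constant. The maps $F_t=\mathrm{id}+t\delta$, $0\le t\le 1$, are injective and fix every fixed point of $F$. Put $\xi=-J\delta$, and assume that all trajectories of $\xi$ are bounded.

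For a smooth path $\gamma$ from $a$ to $b$, consider the loop
$$\Lambda_\gamma=\gamma+[b,Fb]-F\gamma-[a,Fa].$$
It is the boundary of the map $(u,t)\mapsto F_t(\gamma(u))$. For a Borel set $U$, the area formula gives
$$\int_U\operatorname{wind}(\Lambda_\gamma,z)\,dz=\iint \mathbf 1_U\big(F_t\gamma(u)\big)\,\det\big(DF_t\,\gamma'(u),\ \delta(\gamma(u))\big)\,du\,dt. \tag{11}$$

If $U$ is invariant and $\gamma$ is closed, the left side vanishes. So for invariant $U$ it equals $K(\Phi_U(b)-\Phi_U(a))$ for a continuous *flux function* $\Phi_U$, defined up to a constant. We write $\Phi=\Phi_{\mathbb R^2}$.

Since $\det(DF_t\,\xi,\delta)\ge\frac12|\delta|^2$, every $\Phi_U$ is nondecreasing along $\xi$. The function $\Phi$ is strictly increasing away from the fixed points. So every trajectory of $\xi$ accumulates at fixed points of $F$ in both time directions.

Extend $F$ to $S^2=\mathbb R^2\cup\{\infty\}$. A *test disc* is an invariant open topological disc $V\subset S^2$ such that

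- both $V$ and $Z=S^2\setminus V$ contain a finite fixed point, and
- every finite point of $V$ has a bounded forward orbit.

The set $Z$ is connected. The sets $V_r=\{z\in V:\sup_{n\ge0}|F^nz|\le r\}$ exhaust $V\cap\mathbb R^2$. They have finite area and are invariant up to null sets. In particular, almost every point of $V$ is recurrent in both time directions. Below, "fixed point" means a finite fixed point.

**Lemma A.1.** *One can normalize $\Phi_V$ to vanish at all fixed points in $Z$, and $\Phi_Z$ to vanish at all fixed points in $V$. Then*
$$\Phi_V+\Phi_Z=\Phi-E$$
*for a constant $E$. At each point with $\Phi\ne E$, exactly one of $\Phi_V,\Phi_Z$ has the strict sign of $\Phi-E$.*

*Call the corresponding set, $V$ or $Z$, the color of the point. The color is locally constant on $\{\Phi\ne E\}$, and a fixed point with $\Phi\ne E$ belongs to the set of its color.*

*Proof.* Join two fixed points of $V$ by a path $\gamma\subset V\cap\mathbb R^2$. The loop $\Lambda_\gamma$ lies in $V$, so its winding number is constant on $Z$. It vanishes at a fixed point of $Z$, because the paths $F_t\gamma$ avoid that point. Hence $\Phi_Z$ takes the same value at both ends of $\gamma$.

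Next join two fixed points of $Z$ by a smooth path $\gamma$ that avoids a fixed point $o\in V$. For $z\in V\setminus\gamma$, let $n(z)$ be the intersection number of $\gamma$ with a path in $V$ from $o$ to $z$. This is well defined, because a loop in $V$ has the same winding number about both ends of $\gamma$. Since $V$ is invariant and $\operatorname{wind}(\Lambda_\gamma,o)=0$, for almost every $z\in V$ we have, with a fixed sign,
$$\operatorname{wind}(\Lambda_\gamma,Fz)=\pm\big(n(Fz)-n(z)\big).$$
The left side is integrable. Truncating $n$ and using dominated convergence, we see that its integral over each $V_r$ is zero. So its integral over $V$ is zero, and $\Phi_V$ takes the same value at both ends of $\gamma$. This gives the normalization.

At every fixed point, one of $\Phi_V,\Phi_Z$ vanishes. Following $\xi$ forward and backward from an arbitrary point, we obtain
$$\min(\Phi_V,\Phi_Z)\le0\le\max(\Phi_V,\Phi_Z)$$
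everywhere. The remaining statements follow from this and from continuity. ∎

Suppose two branches $b$ and $b'$ cross at a point $z$. Let $\Lambda$ be the loop formed by their arcs from $z$ to $F^2z$. The *lobes* of the crossing are the points about which $\Lambda$ has nonzero winding number.

**Lemma A.2.**

1. *If $V$ is a test disc, every branch lies entirely in $V$ or entirely in $Z$.*
2. *If $V$ is a test disc, the lobes of a crossing lie in the same set, $V$ or $Z$, as the two branches.*
3. *On each side of $b$, the lobes contain a one-sided neighborhood of some point of $b$.*

*Proof.* (1) Suppose a branch of $P$ meets both sets. By invariance $P\in Z$, and the branch contains an open arc $a\subset V$ with both ends in $Z$. This arc divides $V$ into two components. Let $W$ be the one that does not contain a chosen fixed point $o\in V$.

In one time direction $F^n(a)$ tends to $P$. So it eventually avoids any given compact connected subset of $V$ that contains $o$. Then $F^n(W)$ avoids this subset too, which contradicts recurrence.

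(2) Let $o$ be any fixed point. For $\zeta$ on a branch, close the arc from $\zeta$ to $F\zeta$ by the straight segment. This loop avoids $o$, so its winding number about $o$ does not depend on $\zeta$. Letting $\zeta$ tend to the fixed point of the branch, we see that it is zero.

The loop $\Lambda$ is an algebraic sum of four such loops. Hence it has winding number zero about every fixed point. Of the two sets $V$ and $Z$, the one that avoids $\Lambda$ is connected and contains a fixed point. So it avoids the lobes.

(3) Near $Fz$, the loop $\Lambda$ consists of two crossing arcs. On each side of $b$ they bound two regions whose winding numbers differ by one. At least one of these numbers is nonzero. ∎

## Appendix B. A theorem of Ushiki on saddle connections

**Theorem B.1** ([U]). *Let $F$ be a real analytic diffeomorphism of $\mathbb R^2$ that extends to a holomorphic automorphism of $\mathbb C^2$. Then an unstable branch of a hyperbolic saddle $P$ and a stable branch of a hyperbolic saddle $P'$ have no common arc.*

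Our map is a composition of entire shears, so the theorem applies in every plane. We recall a proof of the form used here.

*Proof.* Let $\varphi,\chi:\mathbb C\to\mathbb C^2$ be the injective entire immersions that parametrize the complex unstable manifold of $P$ and the complex stable manifold of $P'$. Let $\Omega$ be the open set of points near which $\varphi=\chi\circ h$ with $h$ holomorphic. A common arc makes $\Omega$ nonempty.

Suppose $t_0\in\partial\Omega$. If $h$ had a finite limit point as $t\to t_0$, two germs of the curves would meet infinitely often and hence coincide. This would give $t_0\in\Omega$. So $h\to\infty$ at $\partial\Omega$.

By Radó's theorem, the function $1/h$, extended by zero, is holomorphic near $t_0$. Thus $t_0$ is a pole of $h$. Then $\chi$ is bounded near infinity, contrary to Liouville's theorem.

Hence $\Omega=\mathbb C$. This forces $P=P'$ and makes the stable and unstable directions at $P$ coincide, which is impossible. ∎
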